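# Thick Quasi-minimal Sets of Analytic Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real-analytic flows with hyperbolic singular points are constructed whose quasi-minimal attractor is nowhere dense and has positive area. They exist on every closed orientable surface of genus at least two. The same method gives an affine interval exchange with a wandering interval and an invariant Cantor set of positive length. It also gives a minimal, uniquely ergodic affine interval exchange which is not ergodic for Lebesgue measure.

## 1 Introduction

### 1.1 Flows with non-trivial recurrence

A *quasi-minimal set* of a surface flow is the closure of a recurrent orbit which is neither a point nor a closed curve. If such a set is nowhere dense and the flow is $C^2$, then it contains singular points, by a theorem of Schwartz [17]. Cherry [6] showed that this situation occurs for analytic flows.

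We ask whether a nowhere dense quasi-minimal set can be *thick*, that is, have positive area. Thick invariant Cantor sets are familiar in class $C^1$ (see [1]), but distortion estimates usually exclude them in higher smoothness. Our question is the counterpart, for flows with singular points, of the Ghys–Sullivan question on exceptional minimal sets of groups acting on the circle. We show that thick quasi-minimal sets exist even in the analytic category.

**Flows of Cherry type.** A vector field on a closed surface will be called *of Cherry type* if:

1. all its zeros are hyperbolic;
2. it has no closed orbits and no saddle connections;
3. it has a nowhere dense quasi-minimal set.

An *affine interval exchange* is a bijection of a half-open interval which is increasing and affine on each of finitely many half-open subintervals.

**Basic notations.** All our examples come from one map. Put $\alpha=2/\sqrt5$. For $x\in[0,1)$ let $e(x)$ be the letter $g$ if $x<1-\alpha$, and the letter $r$ otherwise. The letters act on *states* $j\in\mathbf Z_4$ and change a *height*:
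$$
j\cdot r=j+1,\qquad j\cdot g=-j,\qquad h(r,j)=0,\qquad h(g,j)=c_j:=\cos(\pi j/2).
$$
Words are read from left to right, so that $h(uv,j)=h(u,j)+h(v,j\cdot u)$. The largest value of $h(u',j)$ over the prefixes $u'$ of $u$, including the empty one, is denoted by $M(u,j)$.

On $X=[0,1)\times\mathbf Z_4$, with sheets $X_j=[0,1)\times\{j\}$, define
$$
T(x,j)=\bigl(x+\alpha \bmod 1,\ j\cdot e(x)\bigr),\qquad c(x,j)=h(e(x),j).
$$
The Birkhoff sums of $c$ are denoted by $S_k$, $k\in\mathbf Z$, with $S_{-k}=-S_k\circ T^{-k}$. Given a *slope* $\lambda>1$, a measure $\nu$ is called *conformal* if
$$
\nu(TA)=\int_A\lambda^{c}\,d\nu
$$
for all Borel sets $A$.

**Previous related results.** On the torus, the return map of a Cherry flow with one saddle and one sink is a circle map with a flat interval. In the classes that have been studied, its non-wandering set has measure zero and often dimension zero; see [18], [15] and the references there.

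For finitely generated groups of analytic circle diffeomorphisms, exceptional minimal sets have measure zero [9]. Circle homeomorphisms with irrational rotation number which are $C^2$ diffeomorphisms, or piecewise affine, are ergodic for Lebesgue measure (Katok, Herman; see [11]).

In higher genus, affine interval exchanges can have wandering intervals. Levitt [12] gave the first example. Self-similar examples were found in [3], [2] and [7], and Marmi, Moussa and Yoccoz [14] treated almost every combinatorial type. The constructions in the last four papers blow up an orbit along which the derivative is summable in both directions of time. All the length is placed on that orbit, so the remaining Cantor set is null. Smooth non-affine examples with wandering intervals appear in [4].

We know of no earlier thick quasi-minimal set for a $C^2$ flow with hyperbolic zeros.

### 1.2 Statement of results

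**Theorem 1.** *Let $\Sigma$ be a closed surface, either orientable of genus at least $2$ or non-orientable of genus at least $5$. Then $\Sigma$ carries a real-analytic vector field of Cherry type with a nowhere dense quasi-minimal set $K$ of positive area. The set $K$ is the $\omega$-limit set of every orbit other than the zeros and the stable separatrices of saddles.*

**Theorem 2.** *There is an affine interval exchange with slopes in $\{1/5,1,5\}$ which has a wandering interval, and for which the $\omega$-limit set of every point is one and the same Cantor set of positive Lebesgue measure.*

**Theorem 3.** *There is a minimal, uniquely ergodic affine interval exchange which has an invariant Borel set of positive, but not full, Lebesgue measure. It is conjugate to an eight-fold extension of the rotation by $2/\sqrt5$.*

**Comments.** The proofs combine two properties of the cocycle $\lambda^{S_k}$.

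- No orbit is summable in *both* directions. This forces conformal measures to be non-atomic, and such a measure supplies the length of the Cantor set.
- Some orbit is summable in *one* direction. It supplies the gaps.

The gaps are opened as in [3], and conformal measures are obtained by the usual limiting procedure (compare [8]). Excluding summability by means of repeated blocks is an idea which goes back to Gordon [10].

Unique ergodicity is the point of Theorem 3. Without it, an isometric exchange with two ergodic measures would already give an example.

**An open case.** Theorem 1 does not cover the torus, or the non-orientable surfaces of genus $3$ and $4$. The saddles in our set $K$ have zero divergence, and on the torus Denjoy's inequality obstructs this mechanism. We do not know whether saddles of non-zero divergence can produce a thick set there.

### 1.3 Technical tools

**Sturmian words.** We have $1-\alpha=[0;9,2,8,2,8,\dots]$. Define
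$$
G_0=g,\quad R_0=r,\qquad G_{n+1}=G_nR_n^{8},\qquad R_{n+1}=R_nG_{n+1}^{2}.\tag{1.1}
$$
These are the mirror images of the standard words of slope $1-\alpha$. We use the following classical facts ([13], Chapter 2).

1. The finite words occurring in the codings $(e(x+k\alpha))_{k\in\mathbf Z}$ are exactly the factors of the words $R_n$. We call them *legal*.
2. Let $\Omega$ be the set of two-sided sequences all of whose factors are legal. It has no periodic points. The coding identifies $[0,1)\setminus\mathbf Z\alpha$ with the complement of a countable subset of $\Omega$. Here and below $\mathbf Z\alpha$ is taken modulo $1$.
3. Every sequence in that countable subset has a shift whose future is $e(\alpha)e(2\alpha)\cdots$. For each $n$, this word begins with the eighth power of the mirror image of $R_n$.

Put $p_n=|R_n|$. From (1.1) and induction, $|G_n|\le p_n\le19^n$. Moreover, $R_n$ contains an odd number of letters $r$ and an even number of letters $g$.

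The map $T$ has the compact model $Y=\Omega\times\mathbf Z_4$, where the sequence is shifted and the letter in position $0$ acts on the state. We keep the symbols $T$, $c$, $S_k$ on $Y$, and also on $\{g,r\}^{\mathbf Z}\times\mathbf Z_4$.

**Minimality.** Suppose that $r$ and $g$ act as permutations of a finite set and generate a transitive group. The corresponding extension of the rotation is a return map of a linear flow with irrational slope on a connected square-tiled surface. By Veech's dichotomy [19], it is minimal and uniquely ergodic. In particular, every semi-orbit of $T$ is dense in $X$.

**Analytic cocycles.** On a compact real-analytic manifold, every additive Čech $1$-cocycle of real-analytic functions is a coboundary. This is Cartan's Theorem B [5], combined with Grauert's embedding theorem [16].

## 2 Estimates valid for any slope

### 2.1 Returns of the height

**Lemma 2.1.** *Suppose that a word $u$ has an odd number of letters $r$ and an even number of letters $g$. Then $j\cdot u^4=j$ and $h(u^4,j)=0$ for every $j$.*

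*Proof.* The word acts by $j\mapsto j+\delta$ with $\delta$ odd. The four copies of $u$ therefore start in the four different states, and $h(u^4,j)=\sum_i h(u,i)$.

Both letters commute with $i\mapsto i+2$, and this shift reverses the sign of their heights. Hence $h(u,i+2)=-h(u,i)$, and the sum vanishes. ∎

**Lemma 2.2.** *For every $y\in Y$ and every $n\ge1$, either $S_{4p_n}(y)=0$ or $S_{-4p_n}(y)=0$.*

*Proof.* By (1.1), each $R_m$ with $m>n$ consists of one copy of $R_n$ followed by blocks $G_nR_n^k$ with $k\ge8$. Since $G_n$ is a suffix of $R_n$, every such block has period $p_n$. Its length is at least $8p_n$.

The letters of $y$ in positions $-4p_n,\dots,4p_n$ form a factor of some $R_m$. Position $0$ is preceded by at least $4p_n$ letters, so it lies in one of the blocks. That block contains either the positions $0,\dots,4p_n-1$ or the positions $-4p_n,\dots,-1$. The letters in those positions spell $u^4$, where $u$ is a cyclic permutation of $R_n$. Lemma 2.1 applies to $u$. ∎

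### 2.2 Conformal measures

**Proposition 2.3.** *For every $\lambda>1$ there is a non-atomic conformal probability measure $\nu$ on $X$ with full support.*

*Proof.* Let $y_n\in\{g,r\}^{\mathbf Z}\times\mathbf Z_4$ be the periodic repetition of $R_n$, with a copy starting at position $0$ in state $0$. By Lemma 2.1, $T^{4p_n}y_n=y_n$ and $S_{4p_n}(y_n)=0$. Thus the probability measure $\nu_n$ proportional to
$$
\sum_{0\le k<4p_n}\lambda^{S_k(y_n)}\,\delta_{T^ky_n}\tag{2.1}
$$
is conformal.

Conformality means that $\int(\varphi\circ T)\lambda^c\,d\nu_n=\int\varphi\,d\nu_n$ for all continuous $\varphi$. So it passes to any weak limit point $\nu$. The word $R_n^2$ is legal, hence so is every factor of $y_n$ of length at most $p_n$. Therefore $\nu$ is carried by $Y$.

We have $\nu\{T^ky\}=\lambda^{S_k(y)}\nu\{y\}$. By Lemma 2.2, an atom would produce infinitely many distinct atoms of equal mass. So $\nu$ is non-atomic, and we can regard it as a measure on $X$.

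Finally, suppose that an open interval were null. Then all its preimages would be null. They cover $X$ by minimality, which is a contradiction. ∎

## 3 Escaping orbits: recursion on the heights

### 3.1 The recursion

**Lemma 3.1.** *For all $n\ge0$ and all $j$,*
$$
j\cdot G_n=-j,\quad h(G_n,j)=c_j,\qquad j\cdot R_n=j+1,\quad h(R_n,j)=2n\,c_{j+1}.
$$

*Proof.* For $n=0$ this is the definition. By Lemma 2.1, $R_n^8$ changes neither state nor height, so $G_{n+1}$ has the same effect as $G_n$. Consequently $G_{n+1}^2$ fixes each state $i$ and adds $2c_i$ to the height. The formulas for $R_{n+1}$ follow. ∎

One may picture $R_n^4$ as a walk around a square of side $2n$, with smaller squares attached to its sides. The next proposition bounds how far they protrude. Put
$$
Q_{-1}=0,\qquad Q_n=n(n-1)\quad(n\ge0),
$$
so that $Q_{n+1}=Q_n+2n$ for $n\ge0$.

**Proposition 3.2.** *For every $n\ge0$ the following upper bounds hold.*

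| | $j=0$ | $j=1$ | $j=2$ | $j=3$ |
|---|---|---|---|---|
| $M(G_n,j)\le$ | $Q_{n-1}+1$ | $Q_n$ | $Q_n$ | $Q_{n-1}$ |
| $M(R_n,j)\le$ | $Q_n$ | $Q_{n-1}$ | $Q_n$ | $Q_{n-1}+2n$ |

*Proof.* For $n=0$ all these maxima are zero, except $M(g,0)=1$. Assume the table at level $n$. Its entries are non-decreasing in $n$, so the initial subwords $G_n$ of $G_{n+1}$ and $R_n$ of $R_{n+1}$ already obey the bounds required at level $n+1$.

Read a power of $R_n$ from state $0$. Successive copies start in states $0,1,2,3$ at heights $0,0,-2n,-2n$, and this pattern repeats. By the second row of the table, the height never exceeds $Q_n$. Starting at the other places of the same cycle, we get
$$
M(R_n^8,j)\le Q_n\quad(j=0,1),\qquad M(R_n^8,j)\le Q_{n+1}\quad(j=2,3).
$$

Along the part $R_n^8$ of $G_{n+1}$, the height is at most $c_j+M(R_n^8,-j)$. For $j=0,1,2,3$ this gives respectively
$$
Q_n+1,\qquad Q_{n+1},\qquad Q_{n+1}-1,\qquad Q_n .
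$$
This proves the first row at level $n+1$.

It follows that $M(G_{n+1}^2,0)\le Q_n+2$, and that $M(G_{n+1}^2,i)\le Q_{n+1}$ for $i=1,2,3$. Along the part $G_{n+1}^2$ of $R_{n+1}$, the height is at most $2n\,c_{j+1}+M(G_{n+1}^2,j+1)$. For $j=0,1,2,3$ this gives respectively
$$
Q_{n+1},\qquad Q_n,\qquad Q_{n+1},\qquad Q_n+2(n+1).
$$
This proves the second row. ∎

### 3.2 Summable semi-orbits

**Proposition 3.3.** *Let $\lambda\ge5$. There are points $z^+\in X_1$ and $z^-\in X$, lying on different orbits and with first coordinates outside $\mathbf Z\alpha$, such that*
$$
\sum_{k\ge0}\lambda^{S_k(z^+)}<\infty,\qquad \sum_{k\ge0}\lambda^{S_{-k}(z^-)}<\infty .
$$

*Proof.* Put $B_n=R_n^2G_{n+1}$. By (1.1), $R_{n+1}$ ends with $R_nB_n$. By induction, $B_0B_1\cdots B_n$ is a suffix of $R_{n+1}$. The infinite word $B_0B_1B_2\cdots$ is thus legal, and it is the future of a point $y^+\in Y$ with state $1$.

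Read $B_n$ from state $1$. By Lemma 3.1, its three parts start in states $1,2,3$, and they change the height by $-2n,0,0$. The final state is again $1$. Hence, along the orbit of $y^+$, the block $B_n$ starts in state $1$ at height $-Q_n$.

By Proposition 3.2, the heights along the three parts of $B_n$ are at most
$$
-Q_n+Q_{n-1},\qquad -Q_{n+1}+Q_n,\qquad -Q_{n+1}+Q_n .
$$
Each of these is at most $-2(n-1)$. Since $|B_n|\le19^{n+1}$ and $\lambda^2>19$,
$$
\sum_{k\ge0}\lambda^{S_k(y^+)}\le\sum_{n\ge0}19^{n+1}\lambda^{-2(n-1)}<\infty .
$$

Suppose that the sequence of $y^+$ belonged to the countable subset in fact 2 of Section 1.3. By fact 3 and Lemma 2.1, some iterate $y$ of $y^+$ would satisfy $S_{4p_n}(y)=0$ for all $n$. This contradicts summability. So $y^+$ is the code of a point $z^+\in X_1$ whose first coordinate is outside $\mathbf Z\alpha$.

For $x\notin\mathbf Z\alpha$ put $\iota(x,j)=(1-x,\,2-j)$. We have $e(x-\alpha)=e(1-x)$ and $c_{2-j}=-c_j$. A check of the two letters gives
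$$
\iota\circ T^{-1}=T\circ\iota,\qquad S_{-1}=c\circ\iota .
$$
Thus $S_{-k}=S_k\circ\iota$, and we can take $z^-=\iota(z^+)$. If $z^+$ and $z^-$ were on one orbit, that orbit would be summable in both directions, contrary to Lemma 2.2. ∎

## 4 From measures to lengths

Let $m$ be a finite measure on $X$ with full support. Let $J$ be the disjoint union of the intervals $J_j=[0,m(X_j))$. There is a continuous non-decreasing map $q:J_j\to X_j$ on each sheet which carries Lebesgue measure to $m$. Its fibre over an atom is a closed interval whose length is the mass of the atom. All other fibres are points.

Suppose that $I\subset X$ is an open interval on which $T$ is a translation and $c$ is constant, and that $m(TA)=\lambda^cm(A)$ for all Borel sets $A\subset I$. Then the increasing affine map $F$ from $q^{-1}(I)$ onto $q^{-1}(TI)$ has slope $\lambda^c$, and
$$
q\circ F=T\circ q.\tag{4.1}
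$$

### 4.1 Proof of Theorem 1

Take $\lambda=5$, take $\nu$ from Proposition 2.3, and put
$$
m=\nu+\sum_{k\ge0}\lambda^{S_k(z^+)}\delta_{T^kz^+}.\tag{4.2}
$$
The conformality relation holds for $m$ on all sets which avoid $T^{-1}z^+$. Cut $X$ at this point and at the points with first coordinate $0$ or $1-\alpha$. The construction above then defines an injective, piecewise affine map $F$ of $J$, outside finitely many points.

Put $\Delta_k=q^{-1}(T^kz^+)$ for $k\ge0$. Then $F(\Delta_k)=\Delta_{k+1}$. The map $F$ jumps over $\Delta_0$ at the point $s_0=q^{-1}(T^{-1}z^+)$. Let
$$
C=\overline J\setminus\bigcup_{k\ge0}\operatorname{int}\Delta_k .
$$

**Lemma 4.1.** *The set $C$ is a Cantor set of Lebesgue measure $1$. It is the set of accumulation points of every infinite forward orbit of $F$.*

*Proof.* The measure of $C$ is $\nu(X)=1$. The intervals $\Delta_k$ are pairwise disjoint and avoid the ends of the $J_j$, so $C$ is perfect.

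Let $U$ be an open interval which meets $C$. It is not contained in a fibre of $q$, so it contains $q^{-1}(V)$ for some non-empty open interval $V$. By minimality, $V$ contains a point $T^kz^+$, and hence $U\supset\Delta_k$. This shows that $C$ is nowhere dense.

By minimality and (4.1), every infinite forward orbit of $F$ visits $U$ infinitely often. It visits each $\Delta_k$ at most once, because $T$ has no periodic points. ∎

Appendix A constructs a real-analytic vector field on the orientable surface of genus two with the following properties.

- Its zeros are a hyperbolic source and three hyperbolic saddles $v_1,v_2,v_3$.
- The interiors of the $J_j$ are analytic transversals, with return map $F$.
- One stable separatrix of $v_3$ comes directly from the source. Every other non-constant orbit crosses $J$.
- The remaining stable separatrix of $v_3$ last crosses $J$ at $s_0$. The unstable separatrices of $v_3$ first cross $J$ at the ends of $\Delta_0$.
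- The stable separatrices of $v_1,v_2$ last cross $J$ over $x=1-\alpha$. Their unstable separatrices first cross $J$ over $x=\alpha$.
- Orbits through $\operatorname{int}\Delta_0$ come directly from the source. Every other semi-orbit starting on $J$ returns to $J$ or tends to a saddle.

By (4.1), there are no closed orbits. There are no saddle connections either, because $\alpha$ is irrational and the first coordinate of $z^+$ is not in $\mathbf Z\alpha$.

Let $W$ be the open set of points which tend to the source in negative time, and let $K$ be its complement. Then $W\cap J=\bigcup_k\operatorname{int}\Delta_k$. So $K$ consists of the three saddles and the orbits through $C$. By Lemma 4.1 and Fubini's theorem in flow boxes, $K$ is nowhere dense and has positive area.

Consider a non-constant orbit which is not a stable separatrix. It crosses $J$ infinitely often in positive time. By Lemma 4.1, its $\omega$-limit set contains $C$, and hence $K$. That set cannot meet $W$, since it would then contain the source. Therefore it equals $K$. Taking the orbit inside $K$, we see that $K$ is quasi-minimal. This proves the theorem in genus two.

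Every other surface in the statement is the connected sum of this one with a closed surface $N$. Choose on $N$ an analytic Morse–Smale field with no closed orbits and exactly one sink. Such a field is obtained by approximating a suitable gradient field.

Remove small discs around this sink and around our source, bounded by analytic transversal circles. Identify the two circles by an analytic diffeomorphism. The flows provide analytic collars, so the result is an analytic field on the connected sum.

Only finitely many unstable separatrices arrive at the circle from $N$, and only one point of the circle lies on a stable separatrix of $v_1$, $v_2$ or $v_3$. We choose the identification so that they miss each other. No saddle connection is then created, and $K$ keeps all the stated properties. ∎

### 4.2 Proof of Theorem 2

Again let $\lambda=5$. Add to the measure (4.2) the atoms
$$
\sum_{k\ge0}\lambda^{S_{-k}(z^-)}\delta_{T^{-k}z^-},
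$$
and form $J$ and $q$ for the new measure. Put $\Delta_k=q^{-1}(T^kz^+)$ and $\Delta'_k=q^{-1}(T^{-k}z^-)$.

Conformality now fails only at $T^{-1}z^+$ and at $z^-$. Up to finitely many points, we obtain a piecewise affine bijection $F$ from $J\setminus\Delta'_0$ onto $J\setminus\Delta_0$ which satisfies (4.1).

Both $\Delta'_0$ and $\Delta_0$ have length $1$. Define $F$ on $\Delta_0'$ as the translation onto $\Delta_0$, make $F$ right-continuous, and place the $J_j$ side by side. The result is an affine interval exchange with slopes in $\{1/5,1,5\}$. The chain
$$
\cdots\to\Delta'_1\to\Delta'_0\to\Delta_0\to\Delta_1\to\cdots
$$
is the orbit of a wandering interval.

Every orbit passes through the new branch at most once, and obeys (4.1) at all other times. The proof of Lemma 4.1 therefore applies. The complement in $\overline J$ of the interiors of all the $\Delta_k$ and $\Delta'_k$ is a Cantor set of measure $1$, and it is the $\omega$-limit set of every point. ∎

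### 4.3 Proof of Theorem 3

Take $\lambda=100$. Add to the state a sign $\varepsilon=\pm1$, which $g$ reverses and $r$ preserves. This defines an extension $\widehat T$ of $T$ on $\widehat X=X\times\{\pm1\}$. The letters act transitively on the eight states, so $\widehat T$ is minimal and uniquely ergodic.

The word $R_n$ preserves the sign. We can thus define $\widehat\nu_n$ by (2.1), starting with the sign $+1$. As in Proposition 2.3, any limit point $\widehat\nu$ is a non-atomic conformal measure with full support. We claim that $\int\varepsilon\,d\widehat\nu\neq0$.

Let $\varepsilon_k$ be the sign at time $k$ on the orbit of $y_n$, and put
$$
Z_n=\sum_{0\le k<4p_n}\lambda^{S_k(y_n)-Q_n},\qquad E_n=\sum_{0\le k<4p_n}\varepsilon_k\,\lambda^{S_k(y_n)-Q_n}.
$$
Then $\int\varepsilon\,d\widehat\nu_n=E_n/Z_n$.

Decompose one period of $y_{n+1}$ as
$$
R_{n+1}^4=R_n\;G_n\;\bigl[R_n^8\bigr]\;G_{n+1}\;R_{n+1}\;R_{n+1}\;R_{n+1}.
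$$
The bracketed part starts in state $3$, at height $0$, with sign $-1$. After one copy of $R_n$ it is in state $0$ at height $2n$. It therefore covers the periodic orbit of $y_n$ twice, with heights raised by $2n=Q_{n+1}-Q_n$ and signs reversed. It contributes $2Z_n$ to $Z_{n+1}$ and $-2E_n$ to $E_{n+1}$.

The other six parts start in states $0,1,3,1,2,3$. The first four start at height $0$, and the last two at height $-2(n+1)$. By Proposition 3.2, the height is at most $Q_n$ along all six. They contain at most $4\cdot19^{n+1}$ letters in total, so
$$
|Z_{n+1}-2Z_n|\le76\Bigl(\frac{19}{\lambda^2}\Bigr)^n,\qquad |E_{n+1}+2E_n|\le76\Bigl(\frac{19}{\lambda^2}\Bigr)^n.\tag{4.3}
$$

For $n=1$ we have $Q_1=0$ and $R_1=r\,g\,r^8\,g\,r^8$. The positions at height $0$ in the four copies of $R_1$ are counted below.

| copy of $R_1$ | first | second | third | fourth |
|---|---|---|---|---|
| sign $+1$ | 10 | 2 | 0 | 8 |
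| sign $-1$ | 9 | 0 | 0 | 0 |

The remaining $47$ positions have height at most $-1$. Hence $E_1\ge11-0.47$ and $Z_1\le29+0.47$.

Since $\sum_{n\ge1}76\,(19/\lambda^2)^n2^{-n}<0.1$, the estimates (4.3) give
$$
|E_n|\ge10\cdot2^{n-1},\qquad Z_n\le30\cdot2^{n-1}\qquad(n\ge1).
$$
So $\bigl|\int\varepsilon\,d\widehat\nu\bigr|\ge1/3$, which proves the claim.

Reversal of the sign commutes with $\widehat T$ and preserves $c$. It carries $\widehat\nu$ to a conformal measure $\widehat\nu'$, and $\widehat\nu'\neq\widehat\nu$ by the claim. Put $m=(\widehat\nu+\widehat\nu')/2$. The measures $m$ and $\widehat\nu$ have the same Jacobian, so $d\widehat\nu/dm$ is $\widehat T$-invariant almost everywhere. It is not constant. Thus $m$ is not ergodic.

Finally, $m$ is conformal, non-atomic and of full support. So $q$ is a homeomorphism on each sheet, and $F=q^{-1}\circ\widehat T\circ q$ is an affine interval exchange. It is minimal and uniquely ergodic, and Lebesgue measure corresponds to $m$. ∎

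## Appendix A

Here we build the analytic vector field used in Section 4.1. Let $m$ be the measure (4.2), and put $m'=m-\delta_{z^+}$. Then
$$
m'(TA)=\int_A\lambda^c\,dm\qquad\text{for every Borel set }A.\tag{A.1}
$$

**The surface.** For each $j$ take two triangles in the $(H,t)$-plane.

- The triangle $U_j$ has base $[0,m(X_j)]\times\{0\}$ and apex $(a_j,1)$, where $a_j=m([0,1-\alpha)\times\{j\})$. We identify its base with $\overline{J_j}$.
- The triangle $D_j$ has base $[0,m'(X_j)]\times\{0\}$ and apex $(b_j,-1)$, where $b_j=m'([0,\alpha)\times\{j\})$.

Make the following identifications.

1. Glue the left side of $U_j$ to the right side of $D_{-j}$ by $(H,t)\mapsto(\lambda^{c_j}H+b_{-j},\,t-1)$.
2. Glue the right side of $U_j$ to the left side of $D_{j+1}$ by $(H,t)\mapsto(H-a_j,\,t-1)$.
3. For $j\neq1$, glue the bases of $D_j$ and $U_j$ by the identity.
4. Write $\Delta_0=[u,u+1]\subset J_1$. Glue the base of $D_1$ to that of $U_1$ by the identity where $H\le u$, and by $H\mapsto H+1$ where $H\ge u$.
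5. Attach the strip $\Delta_0\times(-\infty,0]$ along $\Delta_0$. Identify its vertical sides by horizontal translation, and add one point at $t=-\infty$.

The sides in the first two steps match by (A.1). We obtain a closed, connected, oriented surface. Every gluing has the form
$$
(H,t)\mapsto(aH+b,\ t+b'),\qquad a>0 .
$$
Outside finitely many points this gives an analytic atlas in which the field $\partial_t$ is well defined.

**The singular points.** Call the top, left, bottom and right corners of $U_j\cup D_j$ respectively $\mathsf N_j,\mathsf W_j,\mathsf S_j,\mathsf E_j$. Going around a vertex, we meet in order
$$
\mathsf N_j,\quad \mathsf W_{j+1},\quad \mathsf S_{-j-1},\quad \mathsf E_{-j-2},\quad \mathsf N_{j+2},\ \dots
$$
So there are two vertices $v_1,v_2$, each surrounded by eight corners.

The passage from $\mathsf N_j$ to $\mathsf N_{j+2}$ multiplies $H$ by $\lambda^{c_{j+1}-c_{j+2}}$. The next such passage multiplies it by the inverse number. The holonomy around the vertex thus has trivial linear part. It fixes the vertex, so it is the identity.

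A corner $\mathsf S$ contains the upward direction, a corner $\mathsf N$ contains the downward direction, and the other corners contain neither. Hence $(H,t)$ develops a neighbourhood of the vertex as a double branched cover of a disc.

The two ends of $\Delta_0$ are identified to a third point $v_3$. It is surrounded by three half-discs and two quarter-discs, glued by translations. So its neighbourhood is also a double branched cover of a disc.

At each $v_i$, centre the coordinates and use the chart $\zeta$ defined by $\zeta^2=t+iH$. In this chart $\partial_t$ becomes
$$
\dot\zeta=\frac{\bar\zeta}{2|\zeta|^2}.
$$
At the point added to the strip use $\zeta=\exp 2\pi(t+iH)$. There $\partial_t$ becomes $\dot\zeta=2\pi\zeta$. These four charts complete the analytic atlas.

**The vector field.** Take the local field $\dot\zeta=\bar\zeta$ near each $v_i$, the field $\dot\zeta=2\pi\zeta$ near the added point, and $\partial_t$ away from these four points. On overlaps, the local fields differ by positive analytic factors.

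The logarithms of these factors form an additive cocycle, which is a coboundary by Section 1.3. After multiplication by suitable positive analytic functions, the local fields therefore fit together into one analytic vector field. Its zeros are a hyperbolic source and three hyperbolic saddles of zero divergence. The sum of their indices is $-2$, so the surface has genus two.

The orbits are the vertical lines. An orbit starting on $J_j$ rises through $U_j$, enters a triangle $D_i$ by one of the first two gluings, and reaches $J_i$. The resulting map is $F$. The only exceptions are the orbits starting at $a_j$, which tend to $v_1$ or $v_2$, and the orbit starting at $s_0$, which tends to $v_3$.

The unstable separatrices of $v_1,v_2$ issue from the corners $\mathsf S_j$, and so they first cross $J$ over $x=\alpha$. Those of $v_3$ rise from the ends of $\Delta_0$. The strip consists of the orbits from the source to $\operatorname{int}\Delta_0$, together with its seam, which runs from the source to $v_3$. These are the properties listed in Section 4.1. ∎
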